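\documentclass[12pt]{amsart}
\usepackage[top=1in, bottom=1in, left=1.1in, right=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{headthm}{Theorem}
\renewcommand{\theheadthm}{\Alph{headthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{settings}[theorem]{Settings}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\len}{length}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
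\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\setlist[enumerate,1]{label=(\roman*)}

\begin{document}

\title[The Eisenbud-Goto bound in large codimension]{The Eisenbud-Goto bound for smooth varieties of large codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1984 Eisenbud and Goto conjectured that a nondegenerate projective variety of degree $d$ and codimension $h$ has Castelnuovo-Mumford regularity at most $d-h+1$. McCullough and Peeva found singular counterexamples, but the conjecture is still expected to hold for smooth varieties in characteristic zero.

This article proves the smooth case in every dimension $n$, outside a finite range of codimensions: the conjectured bound holds whenever $h\geq 16(n+1)^{2\sqrt n+1}$. For such $h$ and $n\geq3$, only scrolls over curves can attain the bound. All other smooth varieties stay below it by an amount that grows linearly with $h$.
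\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field and $R=K[x_0,\dots,x_N]$. Let $P\subset R$ be a homogeneous prime of height $h$ that contains no linear form, and put $d=\deg(R/P)$. We denote by $X\subset\PP^N$ the variety of $P$ and by $n$ its dimension. As an application of their explicit Stillman bounds, Caviglia, Liang and Meng \cite{CLM} proved that $\reg(R/P)\leq (d^2)\uparrow^{d^4-1}(d+2)$, where $\uparrow$ is Knuth's arrow. Their question originates in the following prediction.

\begin{conjecture}[\cite{EG}]\label{EG}
We have $\reg(P)\leq d-h+1$.
\end{conjecture}

McCullough and Peeva \cite{MP} showed that no polynomial in $d$ bounds $\reg(P)$ for all primes. Their examples are singular, and the main remaining case of Conjecture \ref{EG} is that of smooth varieties in characteristic zero. Gruson, Lazarsfeld and Peskine \cite{GLP} settled curves, and Lazarsfeld \cite{Laz}, following Pinkham \cite{Pin}, settled smooth surfaces. Ran \cite{Ran} studied threefolds in $\PP^N$ with $N\geq9$. Kwak \cite{Kw1,Kw2} obtained the bound up to an additive constant in small dimensions. Noma \cite{No2} and Kwak and Park \cite{KP} proved the part of the conjecture that concerns $\cO_X$. The published bounds on $\reg(P)$ for smooth varieties of arbitrary dimension \cite{BM,BEL,KP} have size about $nd$ once $h>n$.

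Our main result is the exact bound, in every dimension and every degree, for all but finitely many codimensions. From now on $K$ has characteristic zero, and we set
\[
\mu=(n+1)^{\lfloor\sqrt n\rfloor},\qquad \gamma(n)=2\mu^2+16n^2\mu\leq16(n+1)^{2\sqrt n+1}.
\]

\begin{headthm}[See Theorem \ref{main}]\label{A}
If $X$ is smooth and $h\geq\gamma(n)$, then $\reg(P)\leq d-h+1$.
\end{headthm}

The bound is attained by rational normal scrolls. The next result shows that varieties which come close to it must also be scrolls.

\begin{headthm}[See Theorem \ref{nonscroll}]\label{B}
Assume $X$ is smooth, $n\geq3$ and $h\geq\gamma(n)$. If $X$ is not a scroll over a curve, then
\[
\reg(P)\leq d-h-\frac{h-\gamma(n)}{8(n+1)}.
\]
\end{headthm}

We do not prove Conjecture \ref{EG} for smooth varieties with $h<\gamma(n)$, except for scrolls.

Our starting point is Lazarsfeld's method \cite{Laz}, as developed by Kwak \cite{Kw1,Kw2}. A general projection $X\to\PP^{n+1}$ gives a $0$-regular vector bundle $\cE$ on $\PP^{n+1}$ with $\reg(P)\leq c_1(\cE)+2$. If quadrics separate all fibers of the projection, this is the conjectured bound. Otherwise forms of higher degree are needed, and each of them increases $c_1(\cE)$. Beheshti and Eisenbud \cite{BE} proposed to control this loss through the complexity of the fibers, and we use their main theorem to bound it in terms of $n$.

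The real obstacle is to recover the loss, since it is positive as soon as one fiber contains four collinear points. We recover it with the following statement on vector bundles, which improves the usual estimate $\reg(\cE^\vee)\leq c_1(\cE)$.

\begin{headthm}[See Theorem \ref{gain}]\label{C}
Let $\cE$ be a $0$-regular vector bundle on $\PP^m$, $m\geq2$, and let $t\geq0$ be an integer. Suppose that the restriction of $\cE$ to every line has at least $(t+1)m$ summands of positive degree. Then $\cE^\vee$ is $(c_1(\cE)-t)$-regular.
\end{headthm}

Most of the paper is spent checking this hypothesis on every line, including the lines that lie in the image of $X$. Theorem \ref{C} is in the spirit of Green's linear syzygy theorem \cite{Gr}. Theorem \ref{B} is a higher-dimensional counterpart of Noma's improvement of the bound for curves of positive genus \cite{No1}.

The paper is arranged as follows. Section 2 fixes notation and states the results that we quote. Section 3 constructs the bundle $\cE$. Section 4 proves Theorem \ref{C} and reduces its hypothesis to a computation on curves. Section 5 carries out that computation when $X$ is not a scroll. Section 6 treats scrolls, and Section 7 deduces Theorems \ref{A} and \ref{B}.

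\section{Notation}

In this section we collect our conventions and the known results on which the proofs rest.

\begin{notations}
\begin{enumerate}
\item The variety $X\subset\PP^N$ is smooth, irreducible and nondegenerate, of dimension $n$, codimension $h\geq2$ and degree $d$. Its ideal sheaf is $\cI_X$, so $\reg(P)=\reg(\cI_X)$. Its normal bundle is $\cN_X$, its hyperplane class is $H$, and $g$ is the genus of a general curve section.
\item We put $V=R_1$. A subspace $U\subset V$ defines a linear space $\VV(U)\subset\PP^N$. The linear span of a scheme $Z$ is $\langle Z\rangle$. For a space $W$ of linear forms, $|W|$ is the projective space of lines in $W$.
\item We call $X$ a \emph{scroll} if $(X,H)=(\PP(\mathcal V),\cO(1))$ for a vector bundle $\mathcal V$ on a smooth projective curve.
\item If $\cE$ is a vector bundle on $\PP^m$ and $L$ is a line, then $p(\cE,L)$ is the number of summands of positive degree in the splitting of $\cE|_L$.
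\end{enumerate}
\end{notations}

On $\PP^m$, the tensor product of an $i$-regular vector bundle and a $j$-regular sheaf is $(i+j)$-regular. Hence exterior powers of a $0$-regular bundle are $0$-regular \cite[\S1.8.A]{PAG}. If $\cE$ is $0$-regular of rank $r\geq1$, then $\cE^\vee=\wedge^{r-1}\cE\otimes\det\cE^\vee$ gives
\begin{equation}\label{basic}
\cE^\vee\text{ is }c_1(\cE)\text{-regular.}
\end{equation}

\begin{lemma}\label{adj}
If $n\geq3$ and $X$ is not a scroll, then $K_X+(n-1)H$ is nef and $g\geq(h-4)/4$.
\end{lemma}

\begin{proof}
For $n\geq3$, the divisor $K_X+(n-1)H$ is nef unless $X$ is a linear space, a quadric or a scroll \cite[\S7.2]{BS}. On a general surface section $S$ we get $0\leq(K_S+H)^2=K_S^2+4g-4-d$. If $d>2g-2$, then $K_S\cdot H<0$, so $S$ is birationally ruled and $K_S^2\leq9$. In either case $h+1\leq d\leq4g+5$.
\end{proof}

Let $U\subset V$ have dimension $n+2$, and assume that $\Lambda=\VV(U)$ misses $X$. Let $\pi\colon X\to\PP^{n+1}$ be the projection from $\Lambda$, with image $\bar X$. For $z\in X$, let $f_0,\dots,f_n\in\cO_{X,z}$ be the pullbacks of a regular system of parameters at $\pi(z)$. Put $I_z=(f_0,\dots,f_n)$, $A_z=\cO_{X,z}/I_z$, and
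\[
Q_z=A_z^{n+1}\big/\{(\theta(f_0),\dots,\theta(f_n)):\theta\in\Hom(I_z,A_z)\}.
\]

\begin{theorem}[Beheshti-Eisenbud, Mather]\label{BEM}
For general $U$, every fiber $Z$ of $\pi$ satisfies $\sum_{z\in Z}\len Q_z\leq n+1$, and every $A_z$ has embedding dimension at most $\sqrt n$.
\end{theorem}

These are the case $c=1$ of \cite[Theorem 1.1]{BE} and a consequence of \cite[Theorem 2.1]{BE}. The latter is due to Mather \cite{Ma}.

Let $\mathcal J$ be the closure of the set of triples $(x,x',w)$ with $x\neq x'$ in $X$ and $w\in\langle x,x'\rangle$. It is irreducible of dimension $2n+1$, and the projection $s\colon\mathcal J\to\PP^N$ to the last factor has image $\Sec X$.

\begin{definition}\label{good}
We say that $U$ is \emph{good} if the following hold:
\begin{enumerate}
\item $\Lambda\cap X=\emptyset$, and $\pi$ is birational onto $\bar X$;
\item the conclusions of Theorem \ref{BEM} hold;
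\item $s^{-1}(\Lambda)$ is irreducible of dimension $n-1$, and its image spans $\Lambda$.
\end{enumerate}
\end{definition}

If $n\geq3$ and $h\geq3$, then a general $U$ is good. Indeed, Zak's theorem \cite[Theorem II.2.8]{Zak} gives $\dim\Sec X\geq\min\{N,3n/2+1\}$, so $\dim\Sec X\geq n+3$. Since $\Lambda$ has codimension $n+2$, Bertini's theorem \cite[Theorem 1.1]{FL} shows that $s^{-1}(\Lambda)$ is irreducible. Moreover, a general linear section of the nondegenerate variety $\Sec X$ spans the linear space that cuts it out.

\begin{settings}
In Sections 3--5 we assume $n\geq3$ and $h\geq3$, and we put $a=\mu+n$.
\end{settings}

\section{One regular vector bundle $\cE$}

We first bound the fibers of $\pi$. The tool is a lemma of local algebra, proved with the standard technique of derivations of Tate resolutions.

\begin{lemma}\label{loewy}
Let $\fm$ be the maximal ideal of $\cO_{X,z}$ and $q=\len Q_z$. Then $\fm^q\subset I_z$.
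\end{lemma}

\begin{proof}
Write $\cO$, $I$, $A$ for $\cO_{X,z}$, $I_z$, $A_z$. Choose a DG $\cO$-algebra resolution $T$ of $A$ which is free as a graded-commutative algebra, and whose variables of degree one are $\epsilon_0,\dots,\epsilon_n$ with $\mathrm d\epsilon_j=f_j$.

Each $\theta\in\Hom(I,A)$ yields an $\cO$-linear derivation $\partial$ of $T$ of degree $-1$, with $\mathrm d\partial+\partial\mathrm d=0$ and with $\partial\epsilon_j$ a lift of $\theta(f_j)$. To define it on a variable $\tau$ of degree at least two, we need the cycle $\partial(\mathrm d\tau)$ to be a boundary. This follows from acyclicity if $\deg\tau\geq3$. If $\deg\tau=2$, then $\mathrm d\tau=\sum b_j\epsilon_j$ with $\sum b_jf_j=0$, so $\partial(\mathrm d\tau)\in I$.

Take $\theta_0,\dots,\theta_n\in\Hom(I,A)$, with derivations $\partial_0,\dots,\partial_n$. The composite $\partial_0\cdots\partial_n$ induces a cocycle $T_{n+1}\to A$. It is a coboundary, because $\operatorname{Ext}^{n+1}_{\cO}(A,A)=0$. Since $\mathrm d(\epsilon_0\cdots\epsilon_n)\in IT$, the cocycle vanishes on $\epsilon_0\cdots\epsilon_n$. Its value there is $\pm\det(\theta_i(f_j))$. So the zeroth Fitting ideal of the $A$-module $Q_z$ is zero. A composition series of $Q_z$ shows that this Fitting ideal contains $\fm^qA$.
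\end{proof}

\begin{lemma}\label{fibers}
Let $U$ be good. Every fiber $Z$ of $\pi$ has length at most $\mu$, and $R_n\to H^0(\cO_Z(n))$ is surjective. Every point of $\bar X$ has multiplicity at most $\mu$.
\end{lemma}

\begin{proof}
Put $q_z=\len Q_z$, so that $\sum_{z\in Z}q_z\leq n+1$. Fix $z\in Z$. For each other $z'\in Z$ choose a linear form $l_{z'}$ that vanishes at $z'$ but not at $z$. By Lemma \ref{loewy}, $\prod l_{z'}^{q_{z'}}$ vanishes on $Z$ away from $z$, and forms of degree at least $q_z-1$ surject onto $A_z$. This proves surjectivity.

Let $r\leq\lfloor\sqrt n\rfloor$ be the embedding dimension of $A_z$. In suitable local coordinates, $I_z$ contains $n-r$ of the coordinates and the $q_z$-th powers of the others. So the colength and the multiplicity of $I_z$ are both at most $q_z^{r}$. Summing over $z\in Z$ bounds both the length of $Z$ and the multiplicity of $\bar X$ at $\pi(Z)$ by $\mu$.
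\end{proof}

The surjectivity in Lemma \ref{fibers} was predicted in \cite[Conjecture 1.3]{BE}. We only need it as an input to the following construction of Lazarsfeld \cite{Laz}.

Let $U$ be good and write $V=U\oplus W$, so that $\dim W=h-1$. A form of degree $j$ gives a map $\cO_{\PP^{n+1}}(-j)\to\pi_*\cO_X$. The forms of degree $n$ span every fiber of $\pi_*\cO_X(n)$, and these fibers have dimension at most $\mu$. At a given point of $\bar X$, the $a$-tuples of forms that fail to span therefore have codimension at least $a-\mu+1>\dim\bar X$. Thus $a$ general forms of degree $n$ give an exact sequence
\begin{equation}\label{seq}
0\to\cK\to\cG\to\pi_*\cO_X\to0,
\end{equation}
where
\[
\cG=\cO\oplus\bigl(W\otimes\cO(-1)\bigr)\oplus\bigl(\Sym^2W\otimes\cO(-2)\bigr)\oplus\cO(-n)^{a}.
\]
The sheaf $\cK$ is locally free, because $\pi_*\cO_X$ is Cohen-Macaulay of codimension one.

\begin{definition}
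We set $\cE=\cK^\vee(-2)$.
\end{definition}

\begin{proposition}\label{bundle}
The bundle $\cE$ is $0$-regular, and
\[
\operatorname{rank}\cE=\binom{h+1}2+a,\qquad c_1(\cE)=d-h-1+(n-2)a.
\]
If $\cE^\vee$ is $k$-regular for some $k\geq0$, then $\reg(P)\leq k+2$.
\end{proposition}

\begin{proof}
The rank and $c_1$ follow from \eqref{seq} and $c_1(\pi_*\cO_X)=d$. By Serre duality, $0$-regularity of $\cE$ means that $H^j(\cK(1-j))=0$ for $0\leq j\leq n$. For $j=0$ this holds because $X$ is nondegenerate, and for $j=1$ because $X$ is connected. For $j\geq2$ it follows from Kodaira vanishing, which gives $H^{j-1}(\cO_X(1-j))=0$.

Now suppose that $\cK=\cE^\vee(-2)$ is $(k+2)$-regular. Then $H^0(\cG(k+1))\to H^0(\cO_X(k+1))$ is surjective, and it factors through $R_{k+1}$. Also $H^i(\cO_X(k+1-i))$ embeds in $H^{i+1}(\cK(k+1-i))=0$ for $1\leq i\leq n$. So $\cI_X$ is $(k+2)$-regular.
\end{proof}

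\section{Reduction steps}

By \eqref{basic} and Proposition \ref{bundle}, $\reg(P)$ exceeds the conjectured bound by at most $(n-2)a$. In this section we reduce the removal of that term to a question on curves.

\subsection{Lowering the first Chern class}
In this subsection $\cE$ is any $0$-regular vector bundle on $\PP^m$ with $m\geq2$, and $\cQ=T_{\PP^m}(-1)$. Note that $\cQ$ is $0$-regular of rank $m$, that $c_1(\cQ)=1$, and that $\cQ^\vee=\Omega(1)$ is $1$-regular.

\begin{lemma}\label{sub}
If $p(\cE,L)\geq2m$ for all lines $L$, then $\cE$ has a subbundle isomorphic to $\cQ$.
\end{lemma}

\begin{proof}
For a line $L$, let $\mathcal W$ be the kernel of the surjection $\Omega(1)\to\Omega_L(1)$. We claim that $\mathcal W$ is $1$-regular. First, $H^1(\mathcal W)=0$, since $H^0(\Omega_L(1))=H^1(\Omega(1))=0$. Next, $H^2(\mathcal W(-1))=0$, since $H^1(\Omega)\to H^1(\Omega_L)$ is bijective and $H^2(\Omega)=0$. For $i\geq3$ we have $H^i(\mathcal W(1-i))=H^i(\Omega(2-i))=0$.

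It follows that $H^1(\cE\otimes\mathcal W)=0$. Hence restriction to the subbundle $T_L(-1)\cong\cO_L(1)$ of $\cQ|_L$ gives a surjection
\[
\Hom(\cQ,\cE)\to\Hom(\cO_L(1),\cE|_L).
\]
For each $y\in L$, the evaluation map $\Hom(\cQ,\cE)\to\Hom(T_L(-1)_y,\cE_y)$ therefore has rank $p(\cE,L)\geq2m$. The pairs $(y,L)$ form a variety of dimension $2m-1$, so the kernels of these maps do not cover $\Hom(\cQ,\cE)$. Every one-dimensional subspace of a fiber of $\cQ$ has the form $T_L(-1)_y$. So a general map $\cQ\to\cE$ is injective on every fiber.
\end{proof}

\begin{theorem}\label{gain}
Let $t\geq0$ be an integer. If $p(\cE,L)\geq(t+1)m$ for all lines $L$, then $\cE^\vee$ is $(c_1(\cE)-t)$-regular.
\end{theorem}

\begin{proof}
We use induction on $t$. The case $t=0$ is \eqref{basic}. For $t\geq1$, Lemma \ref{sub} gives a quotient bundle $\cE_1=\cE/\cQ$, which is $0$-regular with $c_1(\cE_1)=c_1(\cE)-1$.

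For a globally generated bundle on $L$, the number of trivial summands is the dimension of the space of sections of its dual. So $\cE_1|_L$ has no more trivial summands than $\cE|_L$, and
\[
p(\cE_1,L)\geq p(\cE,L)-m\geq tm.
\]
By induction $\cE_1^\vee$ is $(c_1(\cE)-t)$-regular. Since $c_1(\cE)-t\geq(t+1)m-t\geq1$, the exact sequence $0\to\cE_1^\vee\to\cE^\vee\to\Omega(1)\to0$ finishes the proof.
\end{proof}

\subsection{Restriction to a curve section}
Let $U''\subset V$ have dimension $n-1$, and assume that $C=X\cap\VV(U'')$ has dimension one. Then $C$ is a Gorenstein curve, possibly reducible and nonreduced. Put
\[
V_C=V/U'',\qquad M=H^0(\cO_C(1)),\qquad B=\operatorname{im}\bigl(\Sym^2V_C\to H^0(\cO_C(2))\bigr).
\]
Note that $\dim V_C=h+2$. For $0\neq u\in V_C$, define
\[
\rho_C(u)=\dim(B+uM)-\dim M-(h+1).
\]
We now return to the bundle $\cE$ of Section 3. A subspace $U'\subset U$ of dimension $n$ defines a line $L\subset\PP^{n+1}$, and every line arises in this way.

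\begin{lemma}\label{formula}
Let $U''\subset U'\subset U$ with $U$ good and $C$ a curve, and let $u$ span $U'/U''$. Then $H^0(\cO_C)=K$, the map $V_C\to M$ is injective, and
\[
p(\cE,L)=a+\rho_C(u).
\]
\end{lemma}

\begin{proof}
The space $U''$ defines a plane in $\PP^{n+1}$, in which $L$ is the line $u=0$. Since $U''$ is spanned by a regular sequence on $X$, the sequence \eqref{seq} stays exact on this plane. Write it as $0\to\cK'\to\cG'\to\pi_*\cO_C\to0$.

The restriction of $\cE$ to the plane is $0$-regular. By duality $H^1(\cK')=H^0(\cK'(1))=0$, which gives the first two claims. Also $H^1(\cK'(1))=M/V_C$ and $H^1(\cK'(2))=H^0(\cO_C(2))/B$. The number of trivial summands of $\cE|_L$ is therefore
\begin{align*}
\dim H^0(\cK(2)|_L)&=\dim H^0(\cK'(2))+\dim\ker\bigl(u\colon M/V_C\to H^0(\cO_C(2))/B\bigr)\\
&=\binom{h+3}2-(h+2)+\dim M-\dim(B+uM).
\end{align*}
Subtracting this from $\operatorname{rank}\cE=\binom{h+1}2+a$ gives the formula.
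\end{proof}

\section{Lower bound of $p(\cE,L)$ in terms of the codimension}

In this section we show that $p(\cE,L)$ grows linearly in $h$ on every line, provided that $U$ is general and $X$ is not a scroll.

\begin{settings}\label{set5}
We assume that $X$ is not a scroll, that $h\geq\gamma(n)$, and that $U$ is good. We fix $U'\subset U$ of dimension $n$, with corresponding line $L$, and put $\Sigma=\VV(U')$. Thus $\Sigma\cong\PP^h$ contains $\Lambda$ in codimension two. We take $U''\subset U'$ general of dimension $n-1$ and put $C=X\cap\VV(U'')$.
\end{settings}

\begin{lemma}\label{structure}
The scheme $C$ is a curve, and it is smooth outside $\Sigma$. Write $C=D\cup F_1\cup\dots\cup F_k$, where $D$ is the largest Cohen-Macaulay subcurve supported in $\Sigma$, possibly empty, and the $F_i$ are the remaining components. Then:
\begin{enumerate}
\item $\deg D\leq\mu$ and $k\geq1$;
\item the $F_i$ are general members of one irreducible family $\mathcal F$ of curves, which has dimension $n-1$ and covers $X$;
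\item if $X\cap\Sigma$ has an isolated point at which $C$ is smooth, then $k=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The scheme $C$ is the preimage of a general plane through $L$, so it is a curve. The degree of $D$ is the multiplicity of $\bar X$ along $L$, which is at most $\mu$ by Lemma \ref{fibers}. As $d>\mu$, we get $k\geq1$.

Hence the morphism $X\setminus\Sigma\to\PP^{n-1}$ defined by $U'$ is dominant, and $C\setminus\Sigma$ is its general fiber. Generic smoothness gives the smoothness assertion. Stein factorization, applied to a resolution of the map, gives (ii).

An isolated point $z$ of $X\cap\Sigma$ lies on some $F_i$ for every general $U''$. Since $\mathcal F$ is irreducible, $z$ lies on all its members. This proves (iii).
\end{proof}

\begin{lemma}\label{zeros}
Let $F\subset\PP^N$ be an integral curve and $V_F$ the space of restrictions of linear forms to $F$. Let $T\subset|V_F|$ be closed and irreducible of dimension at least $j$, and let $O\subset F^j$ be dense and open. Then a general member of $T$ vanishes at $z_1,\dots,z_j$ for some $(z_1,\dots,z_j)\in O$.
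\end{lemma}

\begin{proof}
The incidence scheme in $T\times F^j$ is cut out by $j$ equations, and it surjects onto $F^j$. A component dominating $F^j$ has dimension at least $\dim T$ and is finite over $T$. So it also dominates $T$.
\end{proof}

We first treat the case of one moving component, by a variant of Castelnuovo's count of the conditions imposed on quadrics.

\begin{proposition}\label{one}
Assume $k=1$. Let $T'\subset|V_C|$ be irreducible and locally closed of codimension at most $2n$. Then a general $u\in T'$ satisfies
\[
\rho_C(u)\geq\frac{h-2\mu^2}8-\mu-1.
\]
\end{proposition}

\begin{proof}
Write $F=F_1$, $\nu=\deg D\leq\mu$, and $j=\lfloor h/4-1-\mu^2/2\rfloor$.

\emph{Step 1: general zeros of $u$.} The ideal $\cI_F\subset\cO_C$ of $F$ is a pure sheaf of multiplicity $\nu$. It has no sections, since $H^0(\cO_C)=K$. Cutting with a general hyperplane gives $\dim H^0(\cI_F(1))\leq\nu$. So the image of $T'$ in $|V_F|$ has dimension at least $h+1-2n-\mu\geq j$.

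A general hyperplane section of $D$ imposes at least $\min\{\nu,i+1\}$ conditions on forms of degree $i$. Hence
\[
\dim H^0(\omega_D)=\dim H^1(\cO_D)\leq\sum_{i\geq1}\max\{\nu-i-1,0\}\leq\mu^2/2.
\]
The sections of $\omega_C$ that vanish generically on $F$ are those of $\omega_D$, and $\dim H^0(\omega_C)=g$. By Lemma \ref{adj}, $g-\mu^2/2\geq j$. So $j$ general points of $F$ impose independent conditions on $H^0(\omega_C)$.

By Lemma \ref{zeros}, a general $u\in T'$ is nonzero on $F$ and vanishes at smooth points $z_1,\dots,z_j$ of $C$ that are linearly independent and impose independent conditions on $H^0(\omega_C)$. By Riemann-Roch,
\begin{equation}\label{rigid}
\dim H^0(\cO_C(G))=1\quad\text{for every subset }G\subset\{z_1,\dots,z_j\}.
\end{equation}
Let $\Gamma\subset C$ be the zero scheme of $u$. Its one-dimensional part has degree at most $\nu$.

\emph{Step 2: an inequality.} Call $G\subset\{z_1,\dots,z_j\}$ \emph{closed} if $\Gamma\cap\langle G\rangle=G$ as schemes. The empty set is closed. Let $G$ be closed, and let $w\in V_C$ be general among the forms vanishing on $G$. Then $w$ is a nonzerodivisor on $C$. The scheme $Z$ defined in $C$ by $u$ and $w$ is a disjoint union $G\sqcup Z'$ with $\len Z'\leq\nu$.

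A pair $(v,m)\in V_C\times M$ with $wv=um$ is determined by the rational function $m/w$, which is a section of $\mathcal Hom(\cI_Z,\cO_C)$. Because $C$ is Gorenstein, this sheaf contains $\cO_C(G)$ with colength $\len Z'$. By \eqref{rigid}, such pairs form a space of dimension at most $1+\nu$. Therefore $\dim(wV_C+uM)\geq h+1+\dim M-\nu$, and
\begin{equation}\label{ineq}
\rho_C(u)\geq\dim\frac{B+uM}{wV_C+uM}-\nu.
\end{equation}

\emph{Step 3: counting quadrics.} Let $G$ be a maximal closed subset, and let $b$ be its cardinality. The quotient in \eqref{ineq} surjects onto $H^0(\cO_G(2))$. So $\rho_C(u)\geq b-\nu$.

For a second estimate, let $\Gamma'=\Gamma\cap\langle z_1,\dots,z_j\rangle$. Choose coordinates $y_1,\dots,y_j$ on this span for which the $z_i$ are the coordinate points. For $z_i\notin G$, put $\Gamma_i=\Gamma\cap\langle G,z_i\rangle$. By maximality, $\Gamma_i$ strictly contains $G\cup\{z_i\}$, while $\Gamma_i\cap\{y_i=0\}=G$. So the scheme residual to $\{y_i=0\}$ in $\Gamma_i$ contains a subscheme of length two.

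It follows that the quadrics $y_iy_l$, with $z_l\in G\cup\{z_i\}$, span a space of dimension at least two on $\Gamma_i$. They vanish on $G$ and on every other $\Gamma_{i'}$. Together with the $y_l^2$ for $z_l\in G$, they give at least $b+2(j-b)$ independent quadrics on $\Gamma'$.

Now apply \eqref{ineq} to the empty set and restrict to $\Gamma'$. There $uM$ vanishes and $wV_C$ has dimension at most $j$. We get $\rho_C(u)\geq j-b-\nu$. The two estimates give $\rho_C(u)\geq j/2-\mu$, which implies the claim.
\end{proof}

The second case is the one in which the members of $\mathcal F$ have small linear span. Two general points of a general $F\in\mathcal F$ span a line in $\VV(U'')$ that meets $\Sigma$ in one point. Let $\Theta\subset\Sigma$ be the closure of the set of points obtained in this way. It is irreducible.

\begin{proposition}\label{two}
If $\dim\langle\Theta\rangle<h-2$, then $p(\cE,L)\geq h-\mu$.
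\end{proposition}

\begin{proof}
\emph{Step 1: $\dim\Theta\leq1$.} The triples that define $\Theta$ have as closure an irreducible subvariety $\mathcal J'\subset\mathcal J$ of dimension $n+1$, with $s(\mathcal J')=\Theta$. Suppose that $\dim\Theta\geq2$. Then $\Theta$ meets $\Lambda$. So $\mathcal J'\cap s^{-1}(\Lambda)$ is nonempty, and it is cut out in $\mathcal J'$ by two equations. By Definition \ref{good}(iii), it is all of $s^{-1}(\Lambda)$, and therefore $\Lambda\subset\langle\Theta\rangle$. This is impossible, since $\dim\Lambda=h-2$.

\emph{Step 2: a general $F\in\mathcal F$ is not a line.} Suppose it is. The members of $\mathcal F$ meet $\Theta$, so $F$ moves in a family of dimension at least $n-2$ with one point fixed. As $\mathcal F$ covers $X$, the bundle $\cN_{F/X}$ is globally generated. It is also a subbundle of $\cO(1)^{N-1}$. Hence $\deg\cN_{F/X}=\dim H^0(\cN_{F/X}(-1))\geq n-2$. This gives $(K_X+(n-1)H)\cdot F<0$, contrary to Lemma \ref{adj}.

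\emph{Step 3: $\Theta$ is a line.} By Steps 1 and 2, projection from a general $x\in F$ maps $F$ onto the curve $\Theta$. Let $x'\in F$ be another general point and $\theta=\langle x,x'\rangle\cap\Sigma$. The plane spanned by $x$ and the tangent line $T_{x'}F$ meets $\Sigma$ in the tangent line $T_\theta\Theta$. Fixing $x'$ and varying $x$, we see that all general tangent lines of $\Theta$ pass through the point $T_{x'}F\cap\Sigma$. In characteristic zero this forces $\Theta$ to be a line $\ell$. So $F$ is a curve of degree at least two in a plane containing $\ell$.

\emph{Step 4: the projection from $\ell$.} Let $Y\subset\PP^{N-2}$ be the image of $X$ under this projection. It is nondegenerate. It has dimension $n-1$, since the $F$ are contracted and $Y$ dominates $\PP^{n-1}$. In particular $Y$ is not linear.

Blow up $X\cap\ell$ in $X$, with exceptional divisor $E\subset\ell\times\PP^{N-2}$. The morphism from the blowup to $Y$ is given by $H-E$. Its general fiber $\tilde F$ therefore satisfies $E\cdot\tilde F=H\cdot\tilde F\geq2$, and $E$ surjects onto $Y$. If $X\cap\ell$ were finite, it would be a local complete intersection in $X$. The components of $E$ would then map to linear spaces, which is impossible. So $\ell\subset X$.

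Now $E$ is a family of linear spaces $Y_z\cong\PP^{n-2}$ in $Y$, indexed by $z\in\ell$, and $E\to Y$ has degree at least two. The map $z\mapsto Y_z$ to the Grassmannian is nonconstant. We claim that it is not birational onto its image.

If it were, a general point of $Y$ would lie on two different spaces $Y_z$. Then two general members would meet in codimension one, and $Y_z\cap Y_{z'}$ would move in $Y_z$ with $z'$. A general third member would meet two general ones in distinct hyperplanes, so it would lie in their span $\PP^{n-1}$. This would make $Y$ linear, and the claim follows.

The bundle $\cN_X(-1)|_\ell$ is the pullback of the universal quotient bundle under $z\mapsto Y_z$. It has no trivial summand, since $Y$ is nondegenerate. By the claim, it is pulled back from a globally generated bundle along a cover $\ell\to\PP^1$ of degree at least two. So all its summands have degree at least two, and $\cN_X(-2)|_\ell$ is ample.

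\emph{Step 5: comparison with $\cE$.} Local sections of $\cK$ are functions on open subsets of $\PP^N\setminus\Lambda$ that vanish on $X$. This gives a map $\pi^*\cK\to\cN_X^\vee$. Let $z\in X$, and let $Z$ be the fiber of $\pi$ through $z$. At least $h-\mu$ independent linear forms on $\langle\Lambda,z\rangle\cong\PP^{h-1}$ vanish on $Z$. They lift to the fiber of $\cK$ at $\pi(z)$, and their differentials at $z$ are independent. So the map has rank at least $h-\mu$ everywhere.

Finally, $\pi$ maps $\ell$ isomorphically onto $L$. Dualizing gives a map $\cN_X(-2)|_\ell\to\cE|_L$ of rank at least $h-\mu$ from an ample bundle. Its image lies in the sum of the positive summands.
\end{proof}

\begin{theorem}\label{lines}
Assume that $X$ is not a scroll and $h\geq\gamma(n)$. If $U$ is general, then every line $L\subset\PP^{n+1}$ satisfies
\[
p(\cE,L)\geq\frac{h-2\mu^2}{8}.
\]
\end{theorem}

\begin{proof}
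Put $\rho_0=(h-2\mu^2)/8-a$. Let $\mathcal B\subset\Gr(n,V)$ be the set of those $U'$ with the following two properties:
\begin{itemize}
\item some hyperplane $U''\subset U'$ defines a curve $C$ in $X$;
\item for every such $U''$ we have $\rho_C(u)<\rho_0$, where $u$ spans $U'/U''$.
\end{itemize}
This set is constructible. By Lemma \ref{formula}, if $U$ is good and $U'\subset U$, then $U'\in\mathcal B$ exactly when the corresponding line violates the asserted inequality. So we must show that a general $U$ contains no member of $\mathcal B$.

Suppose otherwise. Then there is a smooth irreducible locally closed $T\subset\mathcal B$ such that a general $U$ contains a member of $T$. Since $\dim\Gr(n,U)=2n$, the codimension of $T$ in $\Gr(n,V)$ is at most $2n$. Choose a general flag $U''\subset U'\subset U$ with $U'\in T$. Then $U$ is good, and we are in Settings \ref{set5}. Let $u$ span $U'/U''$.

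The conormal space of $T$ at $U'$ is a subspace of $U'\otimes(V/U')^\vee$ of dimension at most $2n$. So there is a subspace $U'\subset V_1\subset V$, of codimension at most $2n^2$ in $V$ and independent of $U''$, such that
\[
\Hom(U',V_1/U')\subset T_{U'}T.
\]

Let $\Phi$ be the variety of flags $U''\subset U'$ with $U'\in T$. Let $T'$ be the component through our flag of the fiber of $\Phi\to\Gr(n-1,V)$. We view $T'$ as a subvariety of $|V_C|$. It has codimension at most $2n$, and $\rho_C<\rho_0$ on it. By generic smoothness, $T'$ is smooth at $u$, and every element of $V_1$ is a tangent direction to $T'$ at $u$.

If $k=1$, then Proposition \ref{one} contradicts $\rho_C<\rho_0$, because $a\geq\mu+1$. So $k\geq2$.

Consider the constructible set of flags in $\Phi$ for which $X\cap\VV(U')$ has an isolated point where $C$ is smooth. By Lemma \ref{structure}(iii) it is not dense, so it misses a neighborhood of $u$ in $T'$. By Lemma \ref{zeros} with $j=1$, the image of $T'$ in each $|V_{F_i}|$ must then be a single point.

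Differentiating, we find that every form in $V_1$ restricts on $F_i$ to a scalar multiple of $u$. The same holds on every secant line of $F_i$, so $V_1$ vanishes at the point where a general secant line meets $\Sigma$. Thus $\Theta\subset\VV(V_1)$, and $\dim\langle\Theta\rangle<2n^2<h-2$. Proposition \ref{two} now gives $p(\cE,L)\geq h-\mu$, which contradicts $U'\in\mathcal B$.
\end{proof}

\section{The bound for scrolls}

Scrolls can attain the conjectured bound, so they need a separate argument. Niu and Park \cite{NP} proved $\reg(P)\leq d-h+1+g(h-1)$ for them. To remove the last term, we run the argument of Gruson, Lazarsfeld and Peskine \cite{GLP} on the blowup of $\PP^N$ along $X$.

\begin{proposition}\label{scroll}
If $X$ is a scroll, then $\reg(P)\leq d-h+1$.
\end{proposition}

\begin{proof}
Let $X=\PP(\mathcal V)$ over a curve $C_0$ of genus $g$, and put $r=d-h+1$. The kernel $\cM$ of $V\otimes\cO_{C_0}\to\mathcal V$ has rank $h+1$ and degree $-d$, and it has no sections.

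\emph{Step 1: a linear presentation.} Every nonzero quotient bundle of $\cM^\vee$ is globally generated and nontrivial. It therefore has a nonzero section that vanishes somewhere, and hence a line subbundle of positive degree. So $\cM$ is filtered by $h+1$ line bundles of negative degree, and any two of them have total degree at least $-(d-h+1)$. For a general line bundle $\xi$ of degree $d-h+g$, we get
\[
H^1(\wedge^i\cM\otimes\xi)=0\quad(i=0,1,2),\qquad\dim H^0(\xi)=r.
\]
Let $\cL$ be the pullback of $\xi$ to $X$. The subvariety $X\subset C_0\times\PP^N$ is resolved by the Koszul complex on $\cM\boxtimes\cO(-1)$. Twisting by $\xi$ and pushing forward to $\PP^N$ gives an exact sequence
\[
\cO(-1)^{b}\to\cO^r\to\cL\to0
\]
for some $b$.

\emph{Step 2: an exact complex.} Let $\tilde\PP$ be the blowup of $\PP^N$ along $X$, with exceptional divisor $E$. On $\tilde\PP$, the image $\cS$ of $\cO(-1)^b$ is the kernel of the surjection $\cO^r\to\cL|_E$. It is a vector bundle of rank $r$ with determinant $\cO(-E)$. The Eagon-Northcott complex of the surjection $\cO(-1)^b\to\cS$ is a resolution of $\cO(-E)$. Its $i$-th term is a sum of copies of $\Sym^i\cS^\vee(-r-i)$.

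We have $H^q(\PP^N,\cI_X(t))=H^q(\tilde\PP,\cO(t)(-E))$ for all $q$ and $t$. To prove that $\cI_X$ is $r$-regular, it is thus enough to show that
\[
H^q(\tilde\PP,\Sym^i\cS^\vee(-q))=0\qquad\text{for }q>i\geq0.
\]
Locally $\cS^\vee$ has a basis $\epsilon_1/f,\epsilon_2,\dots,\epsilon_r$, where $f$ defines $E$ and the $\epsilon_l$ form a basis of $(\cO^r)^\vee$. Filter $\Sym^i\cS^\vee$ by the order of the pole along $E$. The first piece is a trivial bundle, and $H^q(\tilde\PP,\cO(-q))=0$. The other graded pieces are sums of copies of $\cL^{-j}\otimes\cO_E(jE)$ with $1\leq j\leq i$.

\emph{Step 3: vanishing on $E$.} The sheaf $\cO_E(jE)$ has no direct images on $X$ if $1\leq j<h$. If $j\geq h$, its only direct image is $\Sym^{j-h}\cN_X\otimes\det\cN_X$, in degree $h-1$. So it remains to show that
\[
H^{q'}\bigl(X,\Sym^{j-h}\cN_X\otimes\det\cN_X\otimes\cL^{-j}(-q)\bigr)=0,
\]
where $q>j\geq h$ and $q'=q-h+1$. Here $q'\geq2$, and we may assume $q'\leq n$.

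On a ruling $\PP^{n-1}$ of $X$, the bundle $\cL$ is trivial and there is an exact sequence
\[
0\to\cO\to\cO(1)^{h+1}\to\cN_X\to0.
\]
The restriction of our sheaf to the ruling therefore has a two-term resolution by sums of copies of $\cO(j-h+1-q')$ and $\cO(j-h+2-q')$. These twists are at least $1-n$, so the restriction has no higher cohomology. The cohomology on $X$ is thus that of a sheaf on the curve $C_0$, and it vanishes in degree $q'\geq2$.
\end{proof}

\section{Sharp Eisenbud-Goto bound}

We now combine the previous sections.

\begin{theorem}\label{nonscroll}
Assume $n\geq3$ and $h\geq\gamma(n)$. If $X$ is not a scroll, then
\[
\reg(P)\leq d-h-\frac{h-\gamma(n)}{8(n+1)}.
\]
\end{theorem}

\begin{proof}
Choose $U$ general and put
\[
t=\left\lfloor\frac{h-2\mu^2}{8(n+1)}\right\rfloor-1.
\]
From $\gamma(n)=2\mu^2+16n^2\mu$ and $n^2/(n+1)\geq n-1$ we get
\[
t\geq\frac{h-\gamma(n)}{8(n+1)}+2(n-1)\mu-2\geq0.
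\]
By Theorem \ref{lines}, we may apply Theorem \ref{gain} to $\cE$ with $m=n+1$. So $\cE^\vee$ is $(c_1(\cE)-t)$-regular, and $c_1(\cE)-t\geq0$. Proposition \ref{bundle} gives
\[
\reg(P)\leq d-h+1+(n-2)a-t.
\]
Since $a\leq2\mu$, the right side is at most
\[
d-h-\frac{h-\gamma(n)}{8(n+1)}+3-2\mu.
\]
This proves the theorem, because $\mu\geq4$.
\end{proof}

\begin{theorem}\label{main}
Let $X\subset\PP^N$ be a smooth nondegenerate variety of dimension $n$, codimension $h$ and degree $d$ over an algebraically closed field of characteristic zero, and let $P$ be its ideal. If $h\geq\gamma(n)$, then
\[
\reg(P)\leq d-h+1.
\]
If moreover $n\geq3$ and equality holds, then $X$ is a scroll over a curve.
\end{theorem}

\begin{proof}
The cases $n=1$ and $n=2$ are the theorems of \cite{GLP} and \cite{Laz}. For $n\geq3$, apply Proposition \ref{scroll} if $X$ is a scroll, and Theorem \ref{nonscroll} if it is not.
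\end{proof}

\begin{remark}
Some hypothesis on $h$ is unavoidable in this approach. Lemma \ref{formula} gives $p(\cE,L)\leq a+\binom{h+1}2$, so for small $h$ the gain from Theorem \ref{gain} cannot cover the loss $(n-2)a$. We have not tried to make $\gamma(n)$ as small as the method allows.
\end{remark}

\end{document}
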